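# Minimum-Cost Flow Needs Almost Linearly Many Passes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Van den Brand, Song and Weng showed that a minimum-cost flow can be computed from a stream in subquadratic space with $\tilde O(\sqrt n\log W)$ passes, where $W$ bounds the costs and capacities. We ask what is possible when $W$ is unrestricted.

We prove that every $p$-pass algorithm for minimum-cost flow needs $\tilde\Omega(n^2/p)$ bits of memory, for all $p$ up to $n/\mathrm{polylog}\,n$. The previous bound was $\tilde\Omega(n^2/p^3)$. For algorithms with $\tilde O(n)$ bits, this raises the number of passes needed from $\tilde\Omega(n^{1/3})$ to $\tilde\Omega(n)$. For maximum flow, directed or undirected, we prove a bound of $\tilde\Omega(n^2/p^2)$. All bounds hold even if the edges arrive in random order. As in the earlier lower bounds, the weights are exponential in $p$, but each has a short description.

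In the 2-party model, our result says that every protocol for minimum-cost flow with at most $n/\mathrm{polylog}\,n$ rounds needs $\tilde\Omega(n^2)$ bits. So sending the whole graph is optimal up to logarithmic factors.

## 1 Introduction

Flows are a basic test of what can be computed on a graph that is too large to store. In the minimum-cost flow problem, the input is a directed graph on $n$ vertices with edge capacities $u$, edge costs $c$ and vertex supplies $b$. The goal is a flow $0\le f\le u$ with net outflow $b_v$ at every vertex $v$ that minimizes $c^\top f$. We write $W$ for the largest absolute value in the input.

**Streaming Algorithms.** A streaming algorithm reads the edges in $p$ passes and keeps $S$ bits of memory. Van den Brand, Song and Weng [BSW26] solve minimum-cost flow with $\tilde O(\sqrt n\log W)$ passes and $\tilde O(n^{1.5}\log W)$ words. Their algorithm reports the flow on each edge while reading it in the last pass, so it never stores the answer.

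Assadi, Chen and Khanna [ACK19] proved that computing the value of a maximum flow needs $S=\tilde\Omega(n^2/p^5)$ when capacities may be exponential in $p$. Assadi, Ghosh, Loff, Mittal and Mukhopadhyay [AGLMM24] improved this to $\tilde\Omega(n^2/p^3)$, which is also the best published bound for minimum-cost flow.

In the sequential setting, strongly polynomial algorithms remove all dependence on $W$ from the number of operations. The known lower bounds left room for a streaming analogue, such as an algorithm with $\tilde O(n)$ bits and $\tilde O(\sqrt n)$ passes for all weights.

**Communication Complexity.** In the 2-party model, the edges are split between Alice and Bob. Here $\tilde O(n^{1.5}\log^2W)$ bits suffice [BSW26, GJ25]. A streaming algorithm gives a protocol with about $2p$ messages of $S$ bits each. Since the parties can always exchange their inputs, the best bound that this connection can give is $pS=\tilde\Omega(n^2)$.

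**Reaching the Quadratic Limit.** We prove that bound. Unless an algorithm makes almost $n$ passes, the product of its passes and its memory must be as large as the input, up to logarithmic factors.

### 1.1 Our Results

Throughout, $n$ is sufficiently large and $c_0>0$ is a small absolute constant.

**Theorem 1.1 (Min-cost Flow, Streaming).** *Let $1\le p\le c_0n/\log^4n$. There is $W=2^{O(p\log^2n)}$ for which the following holds. Consider a randomized $p$-pass algorithm for simple acyclic $n$-vertex graphs with integer costs and capacities in $[1,W]$. Suppose that with probability at least $2/3$ it*

*(a) computes the cost of a minimum-cost flow, or*

*(b) reports for every edge a value within $1/3$ of its flow in some minimum-cost flow.*

*Then it uses $\Omega(n^2/(p\log^3n))$ bits of memory. This holds even if the edges arrive in uniformly random order.*

Task (b) is the task solved in [BSW26], and reported values do not count toward the memory. An algorithm with $\tilde O(n)$ bits therefore needs $\tilde\Omega(\min\{n,\log W\})$ passes. An algorithm with $\tilde O(n^{1.5})$ bits needs $\tilde\Omega(\min\{\sqrt n,\log W\})$ passes. To our knowledge, this is the first near-linear pass lower bound for a flow problem, and the first polynomial one in random order.

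We also improve the bound for the problem studied in [ACK19].

**Theorem 1.2 (Max Flow, Streaming).** *Let $1\le p\le\sqrt n$. There is $W=2^{O(p\log^2n)}$ for which the following holds. Consider a randomized $p$-pass algorithm that computes, with probability at least $2/3$, the value of a maximum $st$-flow in simple $n$-vertex graphs with integer capacities in $[1,W]$. Then it uses $\Omega(n^2/(p^2\log^6n))$ bits of memory. This holds for directed and for undirected graphs, even in uniformly random order.*

So $\tilde\Omega(\sqrt n)$ passes are needed to compute the value of a minimum $st$-cut with $\tilde O(n)$ bits.

**Communication Complexity.** Both theorems follow from one statement about protocols.

**Theorem 1.3 (Communication).** *Give each edge independently to Alice or to Bob, with probability $1/2$ each. Consider protocols with at most $r$ messages and success probability at least $2/3$, on graphs as above with $W=2^{O(r\log^2n)}$.*

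1. *If $r\le2c_0n/\log^4n$, each task of Theorem 1.1 needs $\Omega(n^2/\log^3n)$ bits in total.*
2. *If $r\le2\sqrt n$, the task of Theorem 1.2 needs $\Omega(n^2/(r\log^6n))$ bits in total.*

**Regarding the Weights.** In our directed instances, every cost and capacity is a sum of at most two terms $a2^e$ with $|a|,e\le n^{O(1)}$. The whole edge set can thus be written with $O(n^2\log n)$ bits. On such inputs, part 1 of Theorem 1.3 is tight up to logarithmic factors.

The magnitude of the weights is essential to our proofs, as it is in [ACK19]. Our theorems say nothing for $W=\mathrm{poly}(n)$, and we do not give a matching streaming algorithm.

**Space and Bit-Complexity.** We count memory in bits. If it is counted in words of $\log W$ bits, Theorem 1.1 gives $\tilde\Omega(n^2/p^2)$ words. So even $\tilde O(n)$ such words require $\tilde\Omega(\sqrt n)$ passes.

### 1.2 Techniques

The earlier hard instances have about $p$ layers of $n/p$ vertices. A layer has only $(n/p)^2$ edges, and the parties can save a round by communicating one layer. Each of these two facts costs a factor $p$. We remove both losses.

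(i) *Flows evaluate circuits.* With geometrically decreasing capacities, the optimal vertex potentials are the values of a circuit whose gates take weighted order statistics. Geometric capacities go back to the P-completeness proof for maximum flow [GSS82], and they are also used in [ACK19].

(ii) *One gate holds a whole table.* We store a table in the costs of edges that lead toward the sink. A lookup then needs only $O(\log n)$ gates, and all tables share the same linear-size set of auxiliary vertices. This allows $p$ steps with $\tilde\Omega(n^2/p)$ edges each. Encoding data in the breakpoints of a convex function is reminiscent of the lower bounds for two-dimensional linear programming [CC07, AKZ19].

(iii) *A direct sum over the steps.* We give a variant of pointer chasing [NW93] with $k$ steps in which a protocol with $k/4$ messages must pay for a constant fraction of all steps. The construction uses Feistel rounds [LR88] and an XOR extractor of the kind used in the bounded storage model [DM04, Vad04]. The analysis sets aside heavily revealed coordinates, an idea from presampling and lifting [Unr07, GLMWZ16]. Random partitions as a route to random-order bounds are due to [CCM08].

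### 1.3 Other Related Work

For unweighted graphs, reachability and perfect matching need $\Omega(\log n/\log\log n)$ passes with $\tilde O(n)$ space [GO16]. Reachability needs $n^{2-o(1)}$ space for $o(\sqrt{\log n})$ passes [CKPSSY21]. Hoppenworth, Li, Mahabadi and Tarnawski [HLMT26] compute shortest paths with nonnegative polynomial weights in $n^{1/3+o(1)}$ passes and $\tilde O(n)$ space. Bipartite matching has a protocol with $\tilde O(n)$ bits and many rounds [BBEMN22].

## 2 Preliminaries

Logarithms are base 2, and $\tilde O,\tilde\Omega$ hide powers of $\log n$. We write $U_m$ for a uniform $m$-bit string. Two distributions are *$\delta$-close* if their total variation distance is at most $\delta$. A distribution on bit strings has *deficiency at most $\kappa$* if no string is more than $2^\kappa$ times as likely as under the uniform distribution.

In the random-order model, one uniformly random order is drawn and used in every pass. Random bits and computation time are free. In a protocol, Alice and Bob send alternating messages. Bob outputs the optimal value, or, in task (b), each estimate is output by at least one party. The supplies are known to everyone.

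For random variables $Y,V$, we write $\Pr[Y\mid V]$ for the conditional probability of the realized value of $Y$ given the realized value of $V$. This is itself a random variable.

**Fact 2.1.** *Let $q(\cdot\mid v)$ be a probability distribution for each value $v$ of $V$. With probability at least $1-2^{-\lambda}$, we have $q(Y\mid V)\le2^\lambda\Pr[Y\mid V]$.*

*Proof.* The ratio $q(Y\mid V)/\Pr[Y\mid V]$ has expectation at most 1. Apply Markov's inequality. ∎

## 3 Technique Overview

### 3.1 High-Level Idea: A Table in One Vertex

Suppose a vertex $v$ has a supply and several outgoing edges. An optimal flow fills these edges in order of their total cost to the sink. So the marginal cost at $v$ is an order statistic of the numbers "edge cost plus marginal cost at the head".

Give $v$ edges to the sink with costs $a_0<\dots<a_{N-1}$, and one edge for each bit of an address $x$. The edge for bit $i$ has relative capacity $2^i$. It is very cheap if the bit is 0 and very expensive if the bit is 1. Then the address decides how far down the list the supply reaches, and the marginal cost at $v$ is $a_x$.

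We hide the table entry in the low-order part of $a_x$ and recover it by repeated folding. Each lookup shrinks the gap between "cheap" and "expensive" by a factor $2N$. This is why the costs are exponential.

### 3.2 Why a Message Passes Only One Block

Ordinary pointer chasing with random functions is a poor candidate for a direct sum. Trajectories merge, so following all starting points at once quickly becomes cheap. We use permutations of a large state space instead. Each permutation, called a *block*, reads $\mathrm{polylog}\,n$ table entries.

Call a block *light* if little about it has been communicated. A light block maps almost every input to an output that the other party cannot predict. A party can only exploit a block by speaking after learning its input, so each message gets past about one light block. The other blocks are permutations and preserve unpredictability. A protocol with little communication leaves half of the blocks light.

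## 4 A Lower Bound for Walking Through Tables

Fix an integer $k$ with $4\le k<n$, and a power of two $N=2^\nu$ with
$$\max\{10^4k,\sqrt n\}\le N\le n^2. \tag{1}$$
Let $d=\lceil400\log n\rceil$ and $\ell=d\nu$. We read a string $b\in\{0,1\}^\ell$ as $d$ addresses $b_1,\dots,b_d\in\{0,\dots,N-1\}$.

**Definition 4.1 (Table Walk).** A *stage* consists of tables $T_{j,i}:\{0,\dots,N-1\}\to\{0,1\}$ for $j\in[\ell]$ and $i\in[d]$. It defines a map $g:\{0,1\}^\ell\to\{0,1\}^\ell$ by
$$g(b)_j=\bigoplus_{i=1}^dT_{j,i}(b_i).$$
A *block* consists of two stages $g,g'$. It maps a *state* $(a,b)\in\{0,1\}^{2\ell}$ to $(a',b')$, where
$$a'=a\oplus g(b),\qquad b'=b\oplus g'(a').$$
This map is a permutation. The input of Table Walk is a state $w_1$ and $k$ blocks. Block $t$ maps $w_t$ to $w_{t+1}$, and the answer is $w_{k+1}$.

An *assignment* makes each table entry private to Alice, private to Bob, or shared. It is *balanced* if each party has at least $N/5$ private entries in every table. Both parties know the assignment and $w_1$.

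**Theorem 4.2.** *Fix a balanced assignment and the values of the shared entries. Let $w_1$ and the private entries be independent and uniform. Consider a deterministic protocol with at most $k/4$ messages, starting with Alice, and at most $2^{kN/10^4}$ transcripts for each $w_1$. Suppose its answer is determined by the transcript and $w_1$. Then it is correct with probability at most $1/n$.*

In the proof we use
$$\kappa=N/500,\qquad\epsilon=n^{-26},\qquad\Lambda=n^6.$$

### 4.1 The Output of One Block

For a stage $g$ and a party $P$, let $g^P$ be the map obtained by replacing all entries that are not private to $P$ by 0. Then $g(b)$ is the XOR of $g^P(b)$ and a string that depends only on $b$ and the other entries.

**Lemma 4.3.** *Let $Y$ be the entries of one stage that are private to $P$, and let $Z$ be a further bit string. Suppose $(Y,Z)$ has deficiency at most $\kappa$. Then the distance between $(g^P(b),Z)$ and $(U_\ell,Z)$ is at most $\epsilon$ on average over a uniform $b$.*

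*Proof.* Let $Y_j$ be the part of $Y$ in the tables $T_{j,1},\dots,T_{j,d}$, and let $Z_j=(Y_{j+1},\dots,Y_\ell,Z)$. The bits of $g^P(b)$ after the $j$-th are determined by $b$ and $Z_j$. We replace the bits by uniform bits one at a time. The distance is then at most $\sum_j\mathbb E_{Z_j}|\beta_j(b)|$, where
$$\beta_j(b)=\mathbb E\big[(-1)^{g^P(b)_j}\mid Z_j\big].$$

Except with probability $2^{-\kappa}$, the realized value of $Z_j$ has at least $2^{-\kappa}$ times its uniform probability. For such a value, $Y_j$ has conditional deficiency at most $2\kappa$. Draw two independent copies of $Y_j$ from this conditional distribution. Let $h_i$ be their Hamming distance in table $T_{j,i}$. Since the addresses $b_i$ are independent,
$$\mathbb E_b\,\beta_j(b)^2=\mathbb E\prod_{i=1}^d(1-2h_i/N).$$

If the second copy were uniform, $h_i$ would be binomial with mean in $[N/10,N/2]$. By Hoeffding's inequality, it would leave $[N/20,19N/20]$ with probability at most $2e^{-N/200}$. For the actual distribution, this probability is larger by at most a factor $2^{2\kappa}$, so it is at most $2e^{-N/500}$. Therefore
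$$\mathbb E_b\,\beta_j(b)^2\le0.9^d+2de^{-N/500}.$$
By Cauchy–Schwarz, the average distance is at most
$$\ell\Big(2^{-\kappa}+\sqrt{0.9^d+2de^{-N/500}}\Big)\le\epsilon.$$
Here we used $0.9^{d/2}\le n^{-30}$ and $N\ge\sqrt n$. ∎

**Lemma 4.4.** *Let the entries of one block that are private to $P$ have a distribution $\mu$ of deficiency at most $\kappa$. There is a set $\mathcal B$, containing at most a $\sqrt\epsilon$ fraction of the states, with the following property. For every input outside $\mathcal B$ and all values of the other entries, the output of the block is $2\sqrt\epsilon$-close to uniform.*

*Proof.* Let $Z$ be the private entries of $P$ in the second stage. Let $\mathcal B$ consist of the states $(a,b)$ for which $(g^P(b),Z)$ is not $\sqrt\epsilon$-close to $(U_\ell,Z)$. Lemma 4.3 and Markov's inequality bound its size.

Fix $(a,b)\notin\mathcal B$ and the other entries. Then $(a',Z)$ is $\sqrt\epsilon$-close to $(U_\ell,Z)$. If $a'$ were uniform and independent of $Z$, Lemma 4.3 for the second stage would make $(a',(g')^P(a'))$ $\epsilon$-close to uniform. The output $(a',b')$ is a fixed bijective function of that pair. ∎

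### 4.2 Advancing by One Message

Let the protocol have $r\le k/4$ messages, and pad it with empty messages. We use the following notation.

- $P_j$ is the sender of message $j$, and $\Pi_j$ is the list of the first $j$ messages.
- $X^P$ is the string of all entries private to $P$, and $X^P_t$ is its part in block $t$.
- $X_t$ consists of the private entries of both parties in block $t$. For a set $J$ of blocks, we define $X_J$ and $X_J^P$ accordingly.
- $\Omega_s$ consists of $w_1$ and the values of the $2\ell d(s-1)$ entries read while computing $w_s$. It determines $w_s$.

A value of $\Omega_s$ fixes $w_1$ and specific entries. Given $w_1$, a value of $\Pi_j$ restricts the inputs to a rectangle. Hence
$$\text{the two parties' inputs are independent given }(\Pi_j,\Omega_s). \tag{2}$$

For $0\le j\le k$ and $1\le s<t\le k+1$, let $\mathsf{Hidden}(j,s,t)$ be the event
$$\Pr[w_t\mid\Pi_j,\Omega_s,X^{P_{j+1}}]\le\Lambda2^{-2\ell}.$$
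It says that the next sender cannot predict $w_t$. For each value of the conditioning variables, the states that violate this inequality form a fraction less than $1/\Lambda$ of all states. We call them the *likely* states.

For $1\le j\le k$ and $1\le s<t<t'\le k+1$, put $P=P_j$ and
$$I=\{s,\dots,t'-1\}\setminus\{t\},\qquad\mathcal C=(\Pi_j,\Omega_s,X^P_I).$$
Let $\mathsf{Light}(j,s,t,t')$ be the event
$$\Pr[X^P_t\mid\mathcal C]\le\Lambda^{-1}2^{\kappa-|X^P_t|},$$
where $|X_t^P|$ is the length of the string.

**Lemma 4.5.** *For each $t\ge2$, the event $\mathsf{Hidden}(0,1,t)$ fails with probability at most $2/\Lambda$.*

*Proof.* Apply Lemma 4.4 to Bob's uniform entries in block 1. Except with probability $\sqrt\epsilon$, we have $w_1\notin\mathcal B$. Fix such a $w_1$, Alice's input, and Bob's entries in all other blocks. This fixes the likely states and the permutation from $w_2$ to $w_t$. So $w_t$ is $2\sqrt\epsilon$-close to uniform, and it is likely with probability at most $1/\Lambda+2\sqrt\epsilon$. ∎

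**Lemma 4.6.** *For fixed $j,s,t,t'$, the probability that $\mathsf{Hidden}(j-1,s,t)$ and $\mathsf{Light}(j,s,t,t')$ hold but $\mathsf{Hidden}(j,t,t')$ fails is at most $2/\Lambda$.*

*Proof.* Let $P=P_j$ and $Q=P_{j+1}$. Condition throughout on a value of $\mathcal C$. By (2), $X^P$ and $X^Q$ are independent under this conditioning. The state $w_t$ is determined by $\mathcal C$ and $X^Q$. Therefore
$$\Pr[w_t\mid\mathcal C]=\Pr[w_t\mid\Pi_j,\Omega_s,X^P]=\Pr[w_t\mid\Pi_{j-1},\Omega_s,X^P]. \tag{3}$$
The second equality holds because message $j$ is a function of $\Pi_{j-1}$, $w_1$ and $X^P$.

The event $\mathsf{Light}(j,s,t,t')$ now depends only on $X^P_t$. If its conditional probability is at most $1/\Lambda$, we are done. Otherwise, let $\mu$ be the distribution of $X^P_t$ conditioned on this event. It has deficiency at most $\kappa$. Let $\mathcal B$ be the set that Lemma 4.4 gives for $\mu$. By (3),
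$$\Pr[\mathsf{Hidden}(j-1,s,t)\text{ and }w_t\in\mathcal B\mid\mathcal C]\le\Lambda\sqrt\epsilon.$$

Now fix any value of $X^Q$ for which $w_t\notin\mathcal B$. This does not change the distribution of $X^P_t$. Together with $\mathcal C$, it determines $\Omega_t$, and hence the likely states for $\mathsf{Hidden}(j,t,t')$. It also determines the permutation from $w_{t+1}$ to $w_{t'}$.

Under $\mu$, the state $w_{t+1}$ is $2\sqrt\epsilon$-close to uniform, and so is $w_{t'}$. Thus $w_{t'}$ is likely with probability at most $1/\Lambda+2\sqrt\epsilon$. In total we get $\Lambda\sqrt\epsilon+1/\Lambda+2\sqrt\epsilon\le2/\Lambda$. ∎

### 4.3 Most Blocks Are Light

The light blocks depend on the whole execution. This causes no difficulty, because we will apply Lemma 4.6 to all tuples by a union bound.

**Lemma 4.7.** *With probability $1-O(n^{-2})$, there are $h\ge k/4$ and indices*
$$1=t_0<t_1<\dots<t_h<t_{h+1}=k+1$$
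*such that $\mathsf{Light}(j,t_{j-1},t_j,t_{j+1})$ holds for all $j\in[h]$.*

*Proof.* Let $\Sigma=(\Pi_r,\Omega_{k+1})$. For a set $J$ of blocks and a block $t\notin J$, define
$$\Delta(J)=\log\frac{\Pr[X_J\mid\Sigma]}{\Pr[X_J]},\qquad\Delta(t\mid J)=\log\frac{\Pr[X_t\mid\Sigma,X_J]}{\Pr[X_t]}.$$
The blocks are independent, so $\Delta(J\cup\{t\})=\Delta(J)+\Delta(t\mid J)$.

Put $\lambda=k+6\log n$. By (1), $\lambda\le N/4000$. With probability $1-O(n^{-2})$, the following three statements hold.

*(A) For all $J$, we have $\Delta(J)\le kN/8000$.* Indeed, $\Delta(J)\le\log(1/\Pr[\Sigma])$ always holds. The variable $\Sigma$ takes at most $2^{kN/10^4+2\ell+2\ell dk}$ values, and $\ell d=O(\log^3n)$. Apply Fact 2.1 with $q$ uniform and exponent $2\log n$.

*(B) For all $J$ and $t\notin J$, we have $\Delta(t\mid J)\ge-\lambda$.* Apply Fact 2.1 with $q$ uniform on the values of $X_t$, and take a union bound.

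*(C) For all $(j,s,t,t')$ and all $J\supseteq I$ with $t\notin J$, we have*
$$\Pr[X_t^P\mid\mathcal C]\le2^{\lambda+\Delta(t\mid J)-|X^P_t|}.$$
Here $P$, $I$ and $\mathcal C$ are as in the definition of $\mathsf{Light}$. Note that $\mathcal C$ is a function of $(\Sigma,X_J)$. Apply Fact 2.1 with $Y=X_t$ and $V=(\Sigma,X_J)$. Let $q$ draw $X^P_t$ from its distribution given $\mathcal C$, and draw the other party's entries uniformly. The union bound is over at most $2^kn^4$ choices.

Assume (A), (B) and (C). Start with $H=\emptyset$. As long as there are blocks $t\notin H$ and $s\ne t$ with
$$\Delta(t\mid H\cup\{s\})>N/1000,$$
add $s$ and $t$ to $H$. By (B), each step increases $\Delta(H)$ by at least $N/1000-\lambda\ge N/2000$. By (A), there are at most $k/4$ steps. Hence $|H|\le k/2$ at the end.

Let $t_1<\dots<t_h$ be all blocks in $\{2,\dots,k\}\setminus H$. Then $h\ge k/2-1\ge k/4$. For the tuple $(j,t_{j-1},t_j,t_{j+1})$, the set $I$ is contained in $J=H\cup\{t_{j-1}\}$. Since the process has stopped, $\Delta(t_j\mid J)\le N/1000$. Now (C) gives the event $\mathsf{Light}$, because $\lambda+N/1000\le\kappa-\log\Lambda$. ∎

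*Proof of Theorem 4.2.* There are at most $n^4$ tuples $(j,s,t,t')$. So with probability $1-O(n^{-2})$, none of the failures in Lemmas 4.5 and 4.6 occurs and the indices of Lemma 4.7 exist. Induction on $j$ then gives $\mathsf{Hidden}(j,t_j,t_{j+1})$ for $j=0,\dots,h$. In particular, $\mathsf{Hidden}(j,s,k+1)$ holds for some $j\ge r$ and some $s$.

For fixed $j\ge r$ and $s$, the protocol's answer is determined by $(\Pi_j,\Omega_s)$. So the probability that it is correct and $\mathsf{Hidden}(j,s,k+1)$ holds is at most $\Lambda2^{-2\ell}$. Summing over $j$ and $s$, the protocol is correct with probability at most $O(n^{-2})+n^2\Lambda2^{-2\ell}\le1/n$. ∎

## 5 Evaluating Circuits with Flows

### 5.1 Rank Circuits

**Definition 5.1.** A *rank circuit* consists of a *ground* $o$ with value $y_o=0$ and a sequence of gates. Each gate $v$ has a list of *wires* $(j,c,m)$. Here $j$ is the ground or an earlier gate, $c$ is an integer *offset*, and $m$ is a positive integer *weight*. The gate also has a *rank* $\theta_v$, between 1 and the total weight of its wires.

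Its value $y_v$ is the $\theta_v$-th smallest element of the multiset that contains $m$ copies of $y_j+c$ for each wire. Unless stated otherwise, offsets are 0 and weights are 1.

Minimum, maximum and constants are all gates of this kind.

Choose integers $K_v\ge1$ and $e_v\ge0$ for each gate. The *network of the circuit* has the gates and the ground as its vertices. A wire $(j,c,m)$ of $v$ becomes an edge $v\to j$ with cost $c$ and capacity $mK_v$. Gate $v$ has supply
$$b_v=(\theta_v-1)K_v+e_v,$$
and the ground absorbs all supply. We require
$$e_v+(\text{total capacity of the edges entering }v)\le K_v\quad\text{for every gate }v. \tag{4}$$

**Lemma 5.2.** *Under (4), the network has a feasible flow, and the following hold.*

1. *The minimum cost is $\sum_ve_vy_v$ plus a term that does not depend on $e$.*
2. *Every minimum-cost flow saturates the edges with $y_j+c<y_v$ and leaves empty the edges with $y_j+c>y_v$.*

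*Proof.* For an edge $a=(v\to j)$, let $\bar c_a=c_a+y_j-y_v$. Every feasible flow satisfies
$$c^\top f=\sum_vb_vy_v+\sum_a\bar c_af_a\ \ge\ \sum_vb_vy_v+\sum_au_a\min\{\bar c_a,0\}.$$
Equality holds exactly when $f$ saturates the edges with $\bar c_a<0$ and leaves empty those with $\bar c_a>0$. So both claims follow once we construct such a flow.

Process the gates from last to first. When we reach $v$, its inflow is already fixed. By (4), the amount that must leave $v$ lies in $[(\theta_v-1)K_v,\ \theta_vK_v]$. By the definition of $y_v$, its outgoing edges with $\bar c_a<0$ have total capacity at most $(\theta_v-1)K_v$. Those with $\bar c_a\le0$ have total capacity at least $\theta_vK_v$. Saturate the former, and send the rest over edges with $\bar c_a=0$. ∎

### 5.2 Table Lookups with Costs

A gate *signals 1 at level $D>0$* if its value is at least $D$. It *signals 0 at level $D$* if its value is at most $-D$. We represent a bit by two gates, one signalling the bit and one its complement. Minimum and maximum act as AND and OR and preserve the level. Hence six gates compute the XOR of two represented bits, together with its complement.

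**Lemma 5.3.** *Let $D$ be a positive integer. Suppose the $\nu$ bits of an address $x$ are represented at level $2ND$. For any table $T$, there is a circuit of $2\nu+2$ gates that represents $T(x)$ at level $D$. It has $2N$ ground wires. Each entry of $T$ determines the offsets of two of them, and nothing else depends on $T$.*

*Proof.* We measure values in units of $D$. For $h\ge1$, let $\tau_h(z)=|z|-2^h$. This map sends odd integers with $|z|<2^{h+1}$ to odd integers with $|z|<2^h$. Thus $\tau=\tau_1\circ\dots\circ\tau_\nu$ sends odd integers with $|z|<2N$ to $\pm1$.

Consider a pair $\{4i+1,4i+3\}$ in this range. Its elements have the same sign, so for $h\ge2$ the map $\tau_h$ sends it to another pair of the same form. Just before $\tau_1$ is applied, the pair is $\{1,3\}$ or $\{-3,-1\}$. So $\tau$ takes both values $+1$ and $-1$ on every such pair. For each address $x'$, choose
$$a_{x'}\in\{4x'-2N+1,\ 4x'-2N+3\}\quad\text{with}\quad\tau(a_{x'})=2T(x')-1.$$
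Then $-2N<a_0<\dots<a_{N-1}<2N$.

The first gate has rank $N$. It has a ground wire with offset $a_{x'}$ for each $x'$. For $i=0,\dots,\nu-1$, it also has a wire of weight $2^i$ from the gate that signals bit $i$ of $x$. The wires that signal 0 have total weight $N-1-x$, and their values lie below all $a_{x'}$. The wires that signal 1 lie above all $a_{x'}$. So the value of the gate is $a_x$.

The second gate is built in the same way from the offsets $-a_{x'}$ and the complemented bits. Now weight $x$ lies below all offsets. So its value is the $(N-x)$-th smallest of the numbers $-a_{x'}$, which is $-a_x$.

Given gates with values $z$ and $-z$, two further gates compute
$$\tau_h(z)=\max\{z-2^h,\,-z-2^h\},\qquad-\tau_h(z)=\min\{z+2^h,\,-z+2^h\}.$$
After $\nu$ such steps, we have the values $\tau(a_x)$ and $-\tau(a_x)$. ∎

### 5.3 Table Lookups without Costs

For maximum flow we use gates with values in $\{0,1\}$, and only AND, OR and constants. A bit is again represented together with its complement.

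**Lemma 5.4.** *Let $N=M^2$ with $M$ a power of two. Given a represented address $x$, a circuit of $O(M)$ gates and constant depth represents $T(x)$. Each entry of $T$ determines which gates two particular wires read. The number of wires that read any given gate does not depend on $T$.*

*Proof.* Write $x$ as a row and a column. For each row $i$, an AND of address literals gives a gate $R_i$ that is 1 exactly when $i$ is the row of $x$. For each column $j$, an OR of literals gives a gate $C_j$ that is 0 exactly when $j$ is the column of $x$. Add a gate $E_j$ with constant value 1 for each column.

For each row $i$, create two AND gates $A_i$ and $A_i'$, both reading $R_i$. If $T(i,j)=0$, then $A_i$ reads $C_j$ and $A_i'$ reads $E_j$. If $T(i,j)=1$, the two are exchanged. Then $\bigvee_iA_i=T(x)$ and $\bigvee_iA_i'=1-T(x)$. Each $C_j$ and each $E_j$ is read exactly $M$ times. ∎

## 6 Hard Instances and Complete Proof

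We say that a family of flow instances *encodes* Table Walk if it has the following properties.

- The edges occupy a fixed set of *slots*. Each table entry has two slots of its own, and the edges in them depend only on that entry. All other edges depend only on $w_1$.
- Each instance comes in two *variants*, which differ only in data that is independent of the tables.
- The optimal values of the two variants determine $w_{k+1}$.

### 6.1 The Instances

Both constructions use the same choice of capacities. Each circuit below has at most $n$ gates. We assign each gate a depth $\delta(v)\le\delta_{\max}=O(k\log n)$ that exceeds the depth of every gate it may read. The depths do not depend on the tables or on $w_1$. Let $K$ be a power of two in $[2n^3,4n^3)$, and set
$$K_v=2^{2\ell+1}K^{\delta_{\max}-\delta(v)}.$$

There are $2\ell$ output gates, numbered $i=0,\dots,2\ell-1$. Output gate $i$ has $e_v=2^i$ in the first variant and $e_v=2^{i+1}$ in the second. All other gates have $e_v=0$.

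The wires that read a given gate have total weight at most $nN\le n^3$, so (4) holds. Also $\log K_v=O(k\log^2n)$. Write $y_i$ for the value of output gate $i$. By Lemma 5.2, the minimum costs of the two variants differ by
$$\sum_{i=0}^{2\ell-1}2^iy_i. \tag{5}$$

**Lemma 6.1.** *There is a constant $c_1>0$ such that for $4\le k\le c_1n/\log^4n$, Table Walk with $N=\Theta(n^2/(k\log^3n))$ is encoded by minimum-cost flow instances. They are simple acyclic graphs on $n$ vertices with integer costs and capacities in $[1,2^{O(k\log^2n)}]$. Moreover, $w_{k+1}$ is determined by estimates, within $1/3$, of any optimal flow on $2\ell$ fixed edges.*

*Proof.* Let $N$ be the largest power of two that is at most $c_2n^2/(k\log^3n)$, for a small constant $c_2$. Then (1) holds.

*The circuit.* Put $D_h=2(2N)^{2k-h}$ for $h=0,\dots,2k$. Constant gates represent $w_1$ at level $D_0$. Stage $h$ performs its $\ell d$ lookups by Lemma 5.3 with $D=D_h$, and then computes the XORs. Afterward the whole state is represented at level $D_h$.

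For each bit of $w_{k+1}$, add an output gate that takes the median of $-1$, $1$ and the gate signalling that bit. Since $D_{2k}=2$, its value is $2\cdot\text{bit}-1$. Thus (5) determines $w_{k+1}$. By part 2 of Lemma 5.2, the edge from the output gate to the signalling gate is saturated if the bit is 0 and empty if it is 1. This proves the last claim.

The circuit has $O(k\ell d\nu)=O(k\log^4n)$ gates, depth $O(k\log n)$, and $O(k\ell dN)$ ground wires.

*Removing parallel edges.* The only parallel edges come from ground wires. Add $n_0=\lfloor n/4\rfloor$ *exit* vertices, each with an edge to the ground. For a gate with $q$ ground wires, add $\lceil q/n_0\rceil$ *helper* vertices, each with an edge from the gate. All these new edges have cost 0 and a capacity that is a power of two above the total supply.

Replace the $q$ ground edges of the gate by edges with the same costs and capacities, placed on distinct pairs (helper, exit). Feasible flows before and after this change correspond one to one and have equal cost. The number of vertices is at most
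$$n/4+O(k\log^4n)+O(k\ell dN/n),$$
which is at most $n$ for small $c_1$ and $c_2$. Pad with isolated vertices.

*Making the costs positive.* Number the vertices by $\iota$ so that $\iota$ decreases along every edge and $\iota(o)=0$. Let $L$ be a power of two above all absolute costs. Add $L(\iota(v)-\iota(j))$ to the cost of each edge $v\to j$. This adds the known quantity $L\sum_vb_v\iota(v)$ to the cost of every feasible flow. ∎

**Lemma 6.2.** *For $4\le k=O(\sqrt n)$, Table Walk with $N=\Theta(n^2/(k^2\log^6n))$ is encoded by maximum flow instances. They are simple graphs on $n$ vertices with integer capacities in $[1,2^{O(k\log^2n)}]$. The graphs can be chosen directed or undirected.*

*Proof.* Let $M$ be the largest power of two that is at most $c_3n/(k\log^3n)$, and let $N=M^2$. Then (1) holds. Build the circuit from constants for $w_1$, XORs, and the lookups of Lemma 5.4. Within a lookup, give all gates $A_i,A_i'$ the same depth. The output gates are those holding the bits of $w_{k+1}$. There are $O(k\ell dM)$ gates, which is at most $n-2$ for small $c_3$.

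Give every gate $v$ a *spill wire* to the ground, with offset 1 and weight $\theta_v$. This changes no value, because all values are at most 1. A constant-1 gate has only its spill wire, and a constant-0 gate has one further ground wire, with offset 0. In the network of the circuit, the spill edges cost 1 and all other edges cost 0.

*Directed graphs.* Delete the spill edges. Add a source with an edge of capacity $b_v$ to every gate with $b_v>0$, and use the ground as the sink. We claim that
$$\text{maximum flow value}=\sum_vb_v-\text{minimum cost}.$$
Given a flow from the source, put the unused supply of each gate on its spill edge, whose capacity is $\theta_vK_v\ge b_v$. This gives a feasible flow whose cost is the unused supply. Conversely, decompose a feasible flow into paths and discard those that end in a spill edge. This proves the claim. By (5), the two maximum flow values determine $w_{k+1}$.

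*Undirected graphs.* For a gate $v$, let $\sigma_v$ be the capacity of its edges to other gates minus the capacity of its edges from other gates. By Lemma 5.4 and the choice of depths, $\sigma_v$ does not depend on the tables. Let $\gamma_v$ be the capacity from $v$ to the sink. Let $L$ be a power of two above all $|\sigma_v|$.

Forget the directions of the edges between gates. Replace the source and sink edges of each gate $v$ by an edge of capacity $L+2b_v$ to the source and an edge of capacity $L+\sigma_v+2\gamma_v$ to the sink.

Let $A$ be the set of gates on the source side of a cut. Then $\sum_{v\in A}\sigma_v$ is the capacity from $A$ to the other gates minus the capacity in the opposite direction. So the undirected capacity of the cut is twice its directed capacity, plus $L$ times the number of gates. Hence the undirected optimum determines the directed one. ∎

### 6.2 Putting Everything Together

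*Proof of Theorem 1.3.* Suppose a protocol has at most $r$ messages and $C$ bits in total. Set $k=4(r+3)$. Use Lemma 6.1 for part 1, with $c_0$ small enough, and Lemma 6.2 for part 2.

Draw $w_1$ and all table entries uniformly. Independently, give each slot to Alice or Bob at random. An entry is private to a party if that party holds both of its slots, and it is shared otherwise. Each party can then construct its own edges.

Each entry is private to a given party with probability $1/4$, independently of the other entries. By Hoeffding's inequality, the assignment is balanced except with probability $4k\ell d\,e^{-N/200}=o(1)$.

To use a protocol for the optimal value, run it on both variants in parallel. Both runs are correct with probability at least $1/3$, and Bob then announces $w_{k+1}$. For task (b), one run suffices. The parties then use two more messages to announce the bits that their estimates reveal. If necessary, we start with an empty message from Alice.

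This gives a protocol for Table Walk with at most $k/4$ messages and $2^{O(C+k+\ell)}$ transcripts. By averaging, we can fix its coins, a partition of the slots that gives a balanced assignment, and the shared entries, so that it succeeds with probability at least $1/4$.

Theorem 4.2 now gives $C+k+\ell=\Omega(kN)$. Since $N\ge\sqrt n$, this means $C=\Omega(kN)$. In Lemma 6.1 we have $kN=\Theta(n^2/\log^3n)$, and in Lemma 6.2 we have $kN=\Theta(n^2/(r\log^6n))$. ∎

*Proof of Theorems 1.1 and 1.2.* Given a random partition, each party puts its own edges in uniformly random order. Alice's edges followed by Bob's then form a uniformly random order of all edges. To see this, give each edge an independent uniform time in $[0,1]$, and let Alice hold the edges with time below $1/2$.

The parties simulate a $p$-pass algorithm on this stream by exchanging its memory. This takes $2p-1$ messages of $S$ bits each. Every reported value is seen by the party that is running the algorithm at that moment.

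Theorem 1.3 with $r=2p-1$ gives $pS=\Omega(n^2/\log^3n)$ for minimum-cost flow and $pS=\Omega(n^2/(p\log^6n))$ for maximum flow. An algorithm that works for every order also works for a random order, so the bounds apply to it as well. ∎
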